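\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\let\pa=\partial
\let\e=\varepsilon
\let\al=\alpha
\let\la=\lambda
\def\R{\mathbb R}
\def\PP{\mathbb P}
\def\cH{\mathcal H}
\def\cS{\mathcal S}
\def\cX{\mathcal X}
\def\cL{\mathcal L}
\def\tr{\widetilde\rho}
\def\tu{\widetilde u}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\def\eqdefa{\buildrel\hbox{\footnotesize def}\over =}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Inhomogeneous viscous flows originating from point vortices]
{Inhomogeneous viscous flows originating from point vortices of arbitrary circulation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 2-D inhomogeneous Navier-Stokes equations when the initial density is merely bounded from above and away from zero, and the initial vorticity is an arbitrary finite measure. We prove that a global solution exists, that it is unique if the large atoms lie at Lebesgue points of the density, and that it converges to an Oseen vortex if the density has a limit at infinity. This extends to variable density the theorems of Giga-Miyakawa-Osada, Gallagher-Gallay and Gallay-Wayne.
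\end{abstract}

\maketitle

\noindent{\sl Keywords: Inhomogeneous Navier-Stokes, point vortices, Oseen vortex, uniqueness}

\vskip 0.2cm
\noindent{\sl AMS Subject Classification (2020):} 35Q30, 76D03, 35B40

\section{Introduction}

In a planar fluid with unit viscosity and constant density $c$, a point vortex of circulation $\al$ evolves into the Oseen vortex
$$\Theta_{\al,c}(t,x)\eqdefa\al K(x)\bigl(1-e^{-\frac{c|x|^2}{4t}}\bigr),\qquad K(x)\eqdefa\frac{x^\perp}{2\pi|x|^2}.$$
These solutions are the building blocks of a complete theory for flows whose initial vorticity is a finite measure. Whatever the size of the measure, such a flow exists \cite{Cottet,GMO}, is unique \cite{GG} (see also \cite{BM}), and approaches an Oseen vortex for large times \cite{GW}.

All three theorems rest on the decay of the $L^1$ norm of the vorticity. When the density varies, vorticity is created inside the fluid and this bound is lost. One is thus led to ask whether the theorems survive, for instance for a point vortex in a mixture of two liquids.

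The equations in question are
\begin{equation}\label{INS}
\pa_t\rho+\dive(\rho u)=0,\quad \pa_t(\rho u)+\dive(\rho u\otimes u)-\Delta u+\nabla p=0,\quad\dive u=0,
\end{equation}
for $(t,x)\in\R^+\times\R^2$, where $\rho$ is the density, $u$ the velocity and $p$ the pressure. We take initial data of the form
\begin{equation}\label{data}
0<\rho_*\leq\rho_0\leq\rho^*,\qquad u_0=K*\mu+w_0,\qquad\|\mu\|_{\rm tv}+\|w_0\|_{L^2}\leq M,
\end{equation}
where $\mu$ is a finite signed measure and $w_0$ is divergence free.

The case of finite energy, $\mu=0$, is well understood. Smooth solutions are global \cite{LS,Da04}, and weak solutions are constructed in \cite{Lions}. For a density as in \eqref{data}, uniqueness was proved for $u_0\in H^s$, $s>0$, in \cite{PZZ}, for $u_0$ in a critical subspace of $L^2$ in \cite{Da25}, and for all $u_0\in L^2$ in \cite{HSWZ}. See \cite{Violini} for patches surrounded by vacuum. A point vortex, however, has locally infinite energy. The results in critical Besov spaces that we know of, such as \cite{DM,HPZ}, either use a finite third index, which excludes point vortices, or require small data. As for large times, Rodrigues \cite{Rodrigues} proved that Oseen vortices of any circulation are asymptotically stable for \eqref{INS} under small, regular and localized perturbations of the density and the vorticity.

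Large atoms have been treated in several other geometries, always at constant density: vortex rings \cite{GS,LL}, general filaments \cite{BGH}, and a point vortex in a half-plane \cite{DG,WYZ}. In this paper we treat them for \eqref{INS}. Let $x_i$ be the atoms of $\mu$, which are at most countably many, and let $\al_i=\mu(\{x_i\})$. We call $x_i$ a Lebesgue point of $\rho_0$ if there is a constant $c_i$ such that
$$\lim_{r\to0}\frac1{r^2}\int_{B(x_i,r)}|\rho_0-c_i|\,dx=0.$$
Setting $[v]_{q,t}\eqdefa t^{\frac12-\frac1q}\|v\|_{L^q}+t^{1-\frac1q}\|\nabla v\|_{L^q}$, we prove:

\begin{theorem}\label{thmmain}
{\sl There are positive constants $C_0$ and $\eta$, depending only on $(M,\rho_*,\rho^*)$, such that the following holds for all data satisfying \eqref{data}.

$i)$ System \eqref{INS} has a global weak solution (see Definition \ref{defweak}) in the class
\begin{equation}\label{class}
u-e^{t\Delta}u_0\in L^\infty\bigl(]0,T[,L^2\bigr)\cap L^2\bigl(]\tau,T[,H^1\bigr)\quad\mbox{for all }0<\tau<T<\infty.
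\end{equation}
Every such solution satisfies, for all $t>0$,
\begin{equation}\label{thmbound}
\|u(t)-e^{t\Delta}u_0\|_{L^2}+t^{\frac12}\|\nabla u(t)\|_{L^2}+[u(t)]_{\infty,t}\leq C_0.
\end{equation}

$ii)$ The solution is unique if each atom with $|\al_i|>\eta$ is a Lebesgue point of $\rho_0$.

$iii)$ If all the atoms are Lebesgue points of $\rho_0$, then
\begin{equation}\label{short}
\lim_{t\to0}\Bigl[u(t)-\sum_i\Theta_{\al_i,c_i}(t,\cdot-x_i)\Bigr]_{q,t}=0,\qquad2<q\leq\infty.
\end{equation}

$iv)$ If $r^{-2}\int_{B(0,r)}|\rho_0-c_\infty|\,dx\to0$ as $r\to\infty$ for some constant $c_\infty$, then every solution satisfies, with $\al=\mu(\R^2)$,
\begin{equation}\label{long}
\lim_{t\to\infty}\bigl[u(t)-\Theta_{\al,c_\infty}(t)\bigr]_{q,t}=0,\qquad2<q\leq\infty.
\end{equation}}
\end{theorem}

Neither $M$ nor $\rho^*/\rho_*$ is restricted. Uniqueness holds for every measure if $\rho_0$ is continuous, and for every density if $\mu$ has no atoms, as is the case for a vortex sheet. We do not decide uniqueness when a strong vortex sits exactly on a jump of the density. For constant density, Duhamel's formula and the bound $\|u(t)\|_{L^4}\leq Ct^{-1/4}$ show that the solutions of \cite{GG} belong to the class \eqref{class}.

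The strategy comes from the work of L\'evy and Liu \cite{LL} on several vortex rings, which builds on \cite{GG,GS}. One blows up the solution at one atom at a time, so that the rest of the data disappears, identifies the limit as an Oseen vortex, and treats all interactions as errors. As in \cite{LL}, the vorticity is traced back to $t=0$ through the linear advection-diffusion equation driven by the solution itself. Here this can only be done after the blow-up, once the density has become constant. Two further ingredients are needed. The first is a scale invariant bound for large data which does not use the vorticity equation (Proposition \ref{propapriori}). The second is that the particle flow of an Oseen vortex is uniformly Lipschitz, although $\|\nabla\Theta_{\al,c}(t)\|_{L^\infty}$ is not integrable at $t=0$. This allows us to compare two rough densities (Lemmas \ref{lemflow} and \ref{lemdensity}).

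We shall use the following notation. The norm of $L^q(\R^2)$ is $\|\cdot\|_q$, and $\cH$ is the space of divergence free fields in $L^2$. The Leray projector is $\PP$, and $\PP_k$ is its composition with the Fourier cutoff to $\{|\xi|\leq k\}$. We write $\dot v=\pa_tv+u\cdot\nabla v$, $\dive(u\otimes v)=\sum_j\pa_j(u^jv)$, $B_r=B(0,r)$, $I_t=]t/2,t[$ and $I=I_1$. The letter $J$ stands for a compact interval in $]0,\infty[$. Unless otherwise stated, constants $C$ may depend on $\rho_*,\rho^*$ and on Lebesgue exponents, and constants $C_0$ may also depend on $M$.

\section{Decomposition of the flow}

We split the velocity into an explicit singular part and a remainder of finite energy:
$$u=a+w,\qquad a(t)\eqdefa K*e^{t\Delta}\mu.$$
In the first subsection we bound $w$ in $L^2$ uniformly in time. In the second we deduce compactness and existence. In the third we identify the limits of the solution under the rescalings
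\begin{equation}\label{scaling}
\rho_{\la,x}(t,y)\eqdefa\rho(\la^2t,x+\la y),\qquad u_{\la,x}(t,y)\eqdefa\la u(\la^2t,x+\la y),
\end{equation}
which preserve both \eqref{INS} and the constants in \eqref{data}.

\subsection{The linear problem and the a priori bounds}

Young's inequality gives
\begin{equation}\label{bounda}
\|\nabla^ja(t)\|_q\leq C_0t^{\frac1q-\frac{j+1}2}\qquad(j=0,\ q>2,\quad\mbox{or}\quad j=1,2,\ q>1).
\end{equation}
By Plancherel's formula we also have, for $0<s<t$,
\begin{equation}\label{loga}
\|a(t)-a(s)\|_2^2\leq C_0\int_{\R^2}\frac{e^{-s|\xi|^2}-e^{-t|\xi|^2}}{|\xi|^2}\,d\xi\leq C_0\ln\frac ts.
\end{equation}
Condition \eqref{class} is equivalent to the same condition on $w$. It implies that $u\in L^4(J\times\R^2)$ and $u\in L^2_{\rm loc}([0,\infty[\times\R^2)$.

\begin{definition}\label{defweak}
{\sl A weak solution is a pair $(\rho,u)$ with $\rho_*\leq\rho\leq\rho^*$ and $\dive u=0$, which satisfies \eqref{class} and
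$$\iint\rho\dot\psi\,dxdt+\int\rho_0\psi(0)\,dx=0,\qquad\iint\bigl(\rho u\cdot\dot\phi+u\cdot\Delta\phi\bigr)\,dxdt+\int\rho_0u_0\cdot\phi(0)\,dx=0$$
for all functions $\psi$ and all divergence free fields $\phi$ in $C_c^\infty([0,\infty[\times\R^2)$.}
\end{definition}

The density is then weak-$*$ continuous in time. Take $\psi=a\cdot\phi$ on $\{t\geq\tau\}$ and let $\tau\to0$, using that $a(\tau)\to K*\mu$ in $L^1_{\rm loc}$. We find that $w$ solves, in the same weak sense and with initial momentum $\rho_0w_0$,
\begin{equation}\label{eqw}
\pa_t(\rho w)+\dive(\rho u\otimes w)-\Delta w+\nabla p=f\eqdefa(1-\rho)\Delta a-\rho u\cdot\nabla a.
\end{equation}
In view of \eqref{bounda},
\begin{equation}\label{boundf}
\|f(t)\|_q\leq C_0\bigl(1+\|w(t)\|_2\bigr)t^{\frac1q-\frac32},\qquad q\in\{4/3,2\}.
\end{equation}

We first show that weak solutions are strong for positive times. Arguments of this type are known at finite energy, see \cite{Desjardins,HSWZ}. Let $\cS(J)\eqdefa L^2(J,H^2)\cap H^1(J,\cH)$, which is contained in $C(J,H^1)$.

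\begin{lemma}\label{lemlinear}
{\sl $i)$ Let $J=[t_0,t_1]$, $\rho_*\leq\rho\leq\rho^*$, $u\in L^4(J\times\R^2)$, $g\in L^2(J\times\R^2)$ and $v_0\in H^1\cap\cH$. Then the problem $\PP(\rho\dot v-g)=\Delta v$, $v(t_0)=v_0$, has a solution in $\cS(J)$. Any such solution satisfies
$$\sup_J\|\nabla v\|_2+\|(\pa_tv,\nabla^2v)\|_{L^2(J\times\R^2)}\leq C\bigl(\|\nabla v_0\|_2+\|g\|_{L^2(J\times\R^2)}\bigr)\exp\bigl(C\|u\|^4_{L^4(J\times\R^2)}\bigr).$$
$ii)$ For any weak solution of \eqref{INS}, we have $w\in\cS(J)$ for all $J$.}
\end{lemma}

\begin{proof}
$i)$ Multiply the equation by $\pa_tv$, and use the equation again to bound $\Delta v$. This gives
$$\frac d{dt}\|\nabla v\|_2^2+C^{-1}\|(\pa_tv,\nabla^2v)\|_2^2\leq C\|g\|_2^2+C\|u\|_4^2\|\nabla v\|_2\|\nabla^2v\|_2,$$
and the estimate follows from the inequalities of Young and Gronwall. For existence, replace $\PP$ by $\PP_k$ and $v_0$ by $\PP_kv_0$. The map $v\mapsto\PP_k(\rho v)$ is coercive on $\PP_kL^2$, so we obtain a linear ordinary differential equation in that space. Its solution obeys the same estimate, and we take a weak limit as $k\to\infty$.

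$ii)$ By a density argument, \eqref{eqw} can be tested with elements of $\cS(J)$, and the continuity equation gives
\begin{equation}\label{product}
\frac d{dt}\int\rho v\cdot\phi\,dx=\int\rho\bigl(\dot v\cdot\phi+v\cdot\dot\phi\bigr)\,dx,\qquad v,\phi\in\cS(J).
\end{equation}
For almost every $t_0>0$, we have $w(t_0)\in H^1$, and the weakly continuous representative of $\PP(\rho w)$ takes the value $\PP(\rho(t_0)w(t_0))$ at $t_0$. For such $t_0$, let $v$ be given by $i)$ with $g=f$ and $v_0=w(t_0)$. By \eqref{product}, it solves the same linear equation \eqref{eqw} as $w$. Applying $i)$ backward in time, we find $\phi\in\cS(J)$ with $\PP(\rho\dot\phi)+\Delta\phi=w-v$ and $\phi(t_1)=0$. Testing the equation for $w-v$ with $\phi$ yields $\int_J\|w-v\|_2^2\,dt=0$.
\end{proof}

Next we adapt the Fourier splitting method of Schonbek \cite{Schonbek} to the momentum.

\begin{lemma}\label{lemsplit}
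{\sl For $v\in H^1\cap\cH$ and $k>0$, there holds
\begin{equation}\label{split}
\|v\|_2\leq C\bigl(\|\PP_k(\rho v)\|_2+k^{-1}\|\nabla v\|_2\bigr).
\end{equation}
Moreover, if $\|w\|_2\leq R$ on $]0,t]$ with $R\geq1$, and if $k^2t\leq1$, then
\begin{equation}\label{low}
\|\PP_k(\rho w)(t)\|_2\leq\rho^*\|w_0\|_2+C_0\bigl(k^2tR^2+(k^2t)^{\frac14}R\bigr).
\end{equation}}
\end{lemma}

\begin{proof}
The first inequality follows from $\int\rho|v|^2=\int\PP_k(\rho v)\cdot v+\int\rho v\cdot(v-\PP_kv)$. For the second, apply $\PP_k$ to \eqref{eqw} and use Bernstein's inequality $\|\PP_kg\|_2\leq Ck^{\frac2q-1}\|g\|_q$, $1\leq q\leq2$. We get
$$\|\pa_t\PP_k(\rho w)\|_2\leq C\bigl(k^2\|w\|_2^2+k\|a\|_\infty\|w\|_2+k^2\|w\|_2+k^{\frac12}\|f\|_{4/3}\bigr).$$
Now integrate in time, using \eqref{bounda} and \eqref{boundf}.
\end{proof}

The next proposition replaces the $L^1$ bound on the vorticity. The idea is that $\|w\|_2$ can reach a large value only by staying large over very many time scales, and this would dissipate more energy than is available.

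\begin{proposition}\label{propapriori}
{\sl Every weak solution satisfies, for all $t>0$,
\begin{equation}\label{apriori}
\begin{split}
&\|w(t)\|_2+t^{\frac14}\|u(t)\|_4+t^{\frac12}\|\nabla u(t)\|_2\leq C_0,\\
&t^{\frac12}\|(\pa_tu,\nabla^2u)\|_{L^2(I_t\times\R^2)}+t^{-\frac12}\int_0^t\|u(s)\|_\infty\,ds\leq C_0.
\end{split}
\end{equation}}
\end{proposition}

\begin{proof}
We start from a logarithmic energy estimate, in the spirit of \cite{GM}. Let $v(t)=u(t)-a(1)$, which belongs to $\cS(J)$. By \eqref{product},
$$\frac12\frac d{dt}\int\rho|v|^2\,dx+\int\nabla u:\nabla v\,dx=-\int\rho\bigl((v+a(1))\cdot\nabla a(1)\bigr)\cdot v\,dx.$$
Hence $\frac d{dt}\int\rho|v|^2+\|\nabla u\|_2^2\leq C_0(1+\|v\|_2^2)$. Gronwall's lemma, \eqref{bounda} and \eqref{loga} then give
\begin{equation}\label{logenergy}
\|w(1)\|_2^2+\int_t^1\|\nabla w\|_2^2\,ds\leq C_0\bigl(1+\|w(t)\|_2^2+|\ln t|\bigr),\qquad0<t\leq1.
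\end{equation}

Fix $T>0$ and let $R=\sup_{]0,T]}\|w\|_2$, which is finite. Suppose that $R$ is larger than a constant depending only on $(M,\rho_*,\rho^*)$, to be increased below. After a rescaling we may assume that $T\geq1$ and $\|w(1)\|_2\geq R/2$. Put $t_0=\exp(-R^{3/2})$. Since $R^{3/2}$ is negligible compared with $R^2$, \eqref{logenergy} implies
\begin{equation}\label{twofacts}
\inf_{[t_0,1]}\|w\|_2\geq C_0^{-1}R\qquad\mbox{and}\qquad\int_{t_0}^1\|\nabla w\|_2^2\,ds\leq C_0R^2.
\end{equation}
For $t\in[t_0,1]$, we apply Lemma \ref{lemsplit} with $k^2t=\delta/R$, where $0<\delta\leq1$. Together with the first part of \eqref{twofacts}, it gives
$$R\leq C_0\bigl(\delta R+R^{\frac34}+(Rt/\delta)^{\frac12}\|\nabla w(t)\|_2\bigr).$$
Fix $\delta$ so that $C_0\delta\leq1/4$. For $R$ large the first two terms are absorbed, and so $t\|\nabla w(t)\|_2^2\geq C_0^{-1}R$ on $[t_0,1]$. The integral in \eqref{twofacts} is therefore at least $C_0^{-1}R^{5/2}$. This forces $R\leq C_0$, independently of $T$.

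Now \eqref{logenergy} bounds $\nabla w$ in $L^2$, and hence $u$ in $L^4$, on $[\frac14,1]\times\R^2$. We apply Lemma \ref{lemlinear} to $w$, starting from a time in $]\frac14,\frac12[$ at which $\|\nabla w\|_2\leq C_0$. This bounds $w$ in $\cS(\overline I)$, and in particular in $L^2(I,L^\infty)$. The estimates \eqref{apriori} follow by scaling, the last one after summing over the intervals $I_{2^{-j}t}$.
\end{proof}

By \eqref{apriori}, $u$ belongs to $L^1(]0,T[,L^\infty\cap H^1_{\rm loc})$. For such divergence free fields, bounded solutions of the transport equation are renormalized and belong to $C([0,T],L^q_{\rm loc})$ for $q<\infty$, see \cite{DL}. Thus $|\rho-c|$ solves the transport equation for any constant $c$. Testing it with nonincreasing functions of $|x-x_0|+\int_0^t\|u\|_\infty\,ds$, we obtain
\begin{equation}\label{speed}
\int_{B(x_0,r)}|\rho(t)-c|\,dx\leq\int_{B(x_0,r+C_0\sqrt t)}|\rho_0-c|\,dx.
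\end{equation}

\subsection{Compactness and existence}

\begin{lemma}\label{lemcompact}
{\sl Let $(\rho_m,u_m)$ be weak solutions whose data satisfy \eqref{data} with the same constants. Assume that $\rho_{0,m}\to\rho_0$ weak-$*$ in $L^\infty$, $\mu_m\to\mu$ vaguely, and $w_{0,m}\to w_0$ in $L^1_{\rm loc}$. Then a subsequence converges to a weak solution $(\rho,u)$ with data $(\rho_0,K*\mu+w_0)$. The convergence is weak-$*$ for $\rho_m$, and in $C(J,L^2_{\rm loc})$ for $u_m$, for all $J$.}
\end{lemma}

\begin{proof}
Compactness follows from \eqref{apriori} and Ascoli's theorem. Since $\|u_m(t)\|_4\leq C_0t^{-1/4}$, the velocities also converge in $L^2_{\rm loc}([0,\infty[\times\R^2)$. The kernel $K$ is the sum of a continuous function vanishing at infinity and a function of arbitrarily small $L^1$ norm. Hence $K*\mu_m\to K*\mu$ in $L^1_{\rm loc}$, and we can pass to the limit in Definition \ref{defweak}. Finally $a_m\to a$ pointwise, so \eqref{class} follows from \eqref{apriori}.
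\end{proof}

The solution that we construct has a smoother material derivative. Estimates of this kind go back to Hoff \cite{Hoff}; see \cite{PZZ,Da25} for \eqref{INS} at finite energy.

\begin{proposition}\label{propexist}
{\sl There is a weak solution all of whose rescalings \eqref{scaling} satisfy
\begin{equation}\label{regular}
\|u\|_{L^\infty(I,W^{2,4})}+\|\dot u\|_{L^2(I,H^2)}+\|\pa_t\dot u\|_{L^2(I\times\R^2)}\leq C_0.
\end{equation}}
\end{proposition}

\begin{proof}
Approximate the data as in Lemma \ref{lemcompact}, with $2M$ in place of $M$, so that $\rho_{0,m}-\rho_*$, $\mu_m$ and $w_{0,m}$ are in $C_c^\infty$ and $\int\mu_m=0$. The last condition is met by sending a compensating mass to infinity. The initial velocities then belong to every $H^s$, and such data generate global solutions with the same regularity \cite{Da04}. By Lemma \ref{lemcompact} and scaling, it suffices to prove \eqref{regular} for these smooth solutions.

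We work on $[\frac18,1]$ and set $Y=1+\|\pa_tu\|_2$, so that $\int Y^2\,dt\leq C_0$. From $\Delta u=\PP(\rho\dot u)$, \eqref{apriori} and the Gagliardo-Nirenberg inequalities, we get
$$\|(\nabla^2u,\dot u)\|_2+\|\nabla u\|_4^2+\|u\|_\infty^4\leq C_0Y,\qquad\|\nabla\dot u\|_2\leq\|\nabla\pa_tu\|_2+C_0Y^{\frac54}.$$
Differentiating the momentum equation in time and multiplying by $\pa_tu$ gives
\begin{align*}
\frac12\frac d{dt}\int\rho|\pa_tu|^2\,dx+\|\nabla\pa_tu\|_2^2&=-\int\rho u\cdot\nabla(\dot u\cdot\pa_tu)\,dx-\int\rho(\pa_tu\cdot\nabla u)\cdot\pa_tu\,dx\\
&\leq\frac12\|\nabla\pa_tu\|_2^2+C_0Y^{\frac52}.
\end{align*}
Apply Gronwall's lemma from a time in $]\frac18,\frac14[$ at which $Y\leq C_0$. On $[\frac14,1]$, this bounds $\pa_tu$ and $\dot u$ in $L^\infty_tL^2\cap L^2_tH^1$. Since $\|(\nabla^2u,\nabla p)\|_4\leq C\|\dot u\|_4$, it also bounds $\nabla^2u$ and $\nabla p$ in $L^4_tL^4$.

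Let $b=(1-\PP)(u\cdot\nabla u)$, so that $\dot u=v+b$ with $v=\PP\dot u$. As $b$ is a gradient and $\dive b=\operatorname{tr}\bigl((\nabla u)^2\bigr)$, we have on $[\frac14,1]$
$$\|b\|_{H^2}+\|\pa_tb\|_2\leq C_0\bigl(1+\|\nabla^2u\|_4+\|\pa_tu\|_{H^1}\bigr),$$
which is bounded in $L^2_t$. Applying $\pa_t+u\cdot\nabla$ to $\rho\dot u=\Delta u-\nabla p$, we find
$$\PP\bigl(\rho\dot v+\rho\dot b-F\bigr)=\Delta v,\qquad\mbox{where}\quad|F|\leq C|\nabla u|\bigl(|\nabla^2u|+|\nabla p|\bigr).$$
Both $\dot b$ and $F$ are bounded in $L^2([\frac14,1]\times\R^2)$. Lemma \ref{lemlinear}, applied from a time in $]\frac14,\frac12[$ at which $\|\nabla v\|_2\leq C_0$, bounds $v$ in $\cS(\overline I)$. This gives the bounds on $\dot u$ in \eqref{regular}. They imply that $\dot u$ is bounded in $L^\infty(I,H^1)$, and the bound on $u$ follows.
\end{proof}

Solutions with the property stated in Proposition \ref{propexist} will be called \emph{regular}. They satisfy
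\begin{equation}\label{regbounds}
t^{\frac12}\|u(t)\|_\infty+t\|\nabla u(t)\|_\infty+t\|\dot u(t)\|_2+t^{\frac32}\|\nabla\dot u(t)\|_2\leq C_0.
\end{equation}
For regular solutions, \eqref{regular} improves the convergence in Lemma \ref{lemcompact} to
\begin{equation}\label{strong}
u_m\to u\quad\mbox{in }C(J,C^1_{\rm loc}),\qquad\dot u_m\to\dot u\quad\mbox{in }C(J,L^2_{\rm loc}).
\end{equation}

\subsection{Self-similar limits}

The Liouville theorem of \cite{GW} assumes that the vorticity is bounded in $L^1$, which we do not know for our limits. The next proposition replaces this assumption by an $L^2$ bound on the velocity. It also covers the linearized equation, which is needed for uniqueness.

\begin{proposition}\label{propLiouville}
{\sl Let $\Theta=\Theta_{\al,c}$, $\nu=1/c$ and $\beta\in\{0,1\}$. Let $z\in L^\infty(]0,1[,\cH)\cap L^2_{\rm loc}(]0,1],H^1)$ be a weak solution of
\begin{equation}\label{eqLiouville}
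\pa_tz-\nu\Delta z+\PP\dive\bigl(\Theta\otimes z+z\otimes\Theta+\beta z\otimes z\bigr)=0
\end{equation}
such that $z(t)\rightharpoonup0$ in $L^2$ as $t\to0$. Then $z=0$.}
\end{proposition}

\begin{proof}
In this proof, constants may depend on $\al$, $c$ and $z$. By the usual 2-D regularity theory and scaling, $z\in C(]0,1],H^m)$ for all $m$, and $\|z(t)\|_\infty\leq Ct^{-1/2}$. For $1<q<2$ we have $\|\Theta\otimes z\|_q\leq Ct^{\frac1q-1}$ and $\|z\otimes z\|_1\leq C$. Duhamel's formula from $t=0$ thus gives
\begin{equation}\label{zLq}
\|z(t)\|_q\leq C\int_0^t\Bigl((t-s)^{-\frac12}s^{\frac1q-1}+(t-s)^{\frac1q-\frac32}\Bigr)ds\leq Ct^{\frac1q-\frac12}.
\end{equation}
With $V=\Theta+\beta z$ and $g=\curl\Theta$, the vorticity $\zeta=\curl z$ solves
$$\pa_t\zeta+V\cdot\nabla\zeta-\nu\Delta\zeta=-z\cdot\nabla g.$$
Let $S(t,s)$ be the evolution operator of the left-hand side. We want to represent $\zeta$ by means of $S$ from the initial time. As in \cite{GS}, we use the adjoint equation.

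Fix $t\leq1$ and $\psi\in C_c^\infty(\R^2)$, and let $\phi(s)=S(t,s)^*\psi$. Then $\|\phi(s)\|_\infty\leq\|\psi\|_\infty$ and $\int_0^t\|\nabla\phi\|_2^2\,ds<\infty$. The stream function of $V$ is bounded in $BMO$, because $\ln|x|\in BMO$ and $\dot H^1\subset BMO$. By \cite{SSSZ}, bounded smooth solutions of an advection-diffusion equation with such a drift satisfy interior H\"older estimates, depending only on $\nu$ and on this bound. Hence for some $\theta\in]0,\frac12[$ and all $s\leq t/4$, the oscillation of $\phi$ on $[s,2s]\times B(x,\sqrt s)$ is at most $C(s/t)^\theta\|\psi\|_\infty$. Since $|V(s)|\leq Cs^{-1/2}$, the interior gradient estimate for bounded drifts gives
\begin{equation}\label{gradphi}
\|\nabla\phi(s)\|_\infty\leq C(t-s)^{-\frac12}(t/s)^{\frac12-\theta}\|\psi\|_\infty,\qquad0<s<t.
\end{equation}
Choose $s_m\to0$ with $\|\nabla\phi(s_m)\|_2\leq s_m^{-1/2}$, and let $q'$ be conjugate to $q$. By \eqref{zLq}, \eqref{gradphi} and interpolation,
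$$\Bigl|\int\zeta(s_m)\phi(s_m)\,dx\Bigr|\leq\|z(s_m)\|_q\|\nabla\phi(s_m)\|_{q'}\leq C_{t,\psi}\,s_m^{\theta(1-\frac2{q'})-\frac1{q'}}.$$
This tends to $0$ if $q$ is close to $1$. Therefore, in the sense of distributions,
\begin{equation}\label{representation}
\zeta(t)=-\lim_{m\to\infty}\int_{s_m}^tS(t,s)\dive(gz)(s)\,ds.
\end{equation}

Suppose that $\beta=1$. Since $\|gz(s)\|_1\leq Cs^{-1/2}$, \eqref{gradphi} and \eqref{representation} give $\|\zeta(t)\|_1\leq C$. Thus $\omega=g+\zeta$ is a solution of the 2-D vorticity equation which is bounded in $L^1$ and tends weakly to $\al\delta_0$. It lies in $C(]0,1],L^1\cap L^\infty)$, because $\omega(t)=S(t,s)\omega(s)$. Proposition 1.3 of \cite{GW} states that the only such solution is $g$. Hence $z=0$.

Suppose that $\beta=0$. We use the self-similar variables
$$\xi=\frac x{\sqrt{\nu t}},\qquad\tau=\ln t,\qquad\zeta(t,x)=\frac1{\nu t}W(\tau,\xi),$$
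and the space $\cX=L^2(e^{|\xi|^2/4}d\xi)$. The operator $\cL=\Delta+\frac12\xi\cdot\nabla+1$ is self-adjoint in $\cX$, and $\cL\leq-\frac12$ on functions of zero mean \cite{GW}. Transport by $\Theta$ is skew-symmetric in $\cX$, because the weight is radial. So, in these variables, $S(t,s)$ has norm at most $(s/t)^{1/2}$ on functions of zero mean. The source $\dive(gz)(s)=z\cdot\nabla g$ has zero mean, and its profile has norm at most $C\|z(s)\|_2/s$ in $\cX$. By \eqref{representation}, $W$ has zero mean and is bounded in $\cX$ for $\tau\leq0$.

We can now perform the energy estimate in $\cX$. As in \cite{GW}, the source does not contribute. Indeed, its contribution is a multiple of
$$\int(x\cdot z)\zeta\,dx=\frac12\iint(x-y)\cdot K(x-y)\,\zeta(x)\zeta(y)\,dxdy=0.$$
Hence $\|W(\tau)\|_\cX\leq e^{-(\tau-\tau')/2}\|W(\tau')\|_\cX$ for $\tau'<\tau$. Letting $\tau'\to-\infty$ gives $W=0$.
\end{proof}

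\begin{proposition}\label{propblowup}
{\sl Let $(\rho,u)$ be a weak solution. If $x_i$ is a Lebesgue point of $\rho_0$, then $u_{\la,x_i}\to\Theta_{\al_i,c_i}$ as $\la\to0$. Under the assumption of Theorem \ref{thmmain} $iv)$, $u_{\la,0}\to\Theta_{\al,c_\infty}$ as $\la\to\infty$. The convergence holds in $C(J,L^2_{\rm loc})$, and in the sense of \eqref{strong} if the solution is regular.}
\end{proposition}

\begin{proof}
In the first case, the rescaled measures tend vaguely to $\al_i\delta_0$, and the rescaled initial densities tend to $c_i$ in $L^1_{\rm loc}$. In the second case the limits are $\al\delta_0$ and $c_\infty$. In both cases the rescalings of $w_0$ tend to $0$ in $L^1_{\rm loc}$: this is clear for $w_0\in C_c$, and follows in general by density in $L^2$.

By Lemma \ref{lemcompact}, any sequence of rescalings has a subsequence converging to a weak solution with the limiting data. Its density is constant by \eqref{speed}. The difference between its velocity and the Oseen vortex is bounded in $L^2$ by \eqref{loga} and \eqref{apriori}. It solves \eqref{eqLiouville} with $\beta=1$ and zero initial value. By Proposition \ref{propLiouville} and scaling, it vanishes for all times.
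\end{proof}

Away from the large atoms, no information on the density is needed.

\begin{lemma}\label{lemsmall}
{\sl For each $\e\in]0,\frac12[$ there is $\eta\in]0,\e]$, depending only on $\e$ and $(M,\rho_*,\rho^*)$, with the following property. If the data of a regular solution satisfy $|\mu|(B_{1/\eta})+\|w_0\|_{L^2(B_{1/\eta})}\leq2\eta$, then
\begin{equation}\label{small}
\sup_{\e\leq t\leq1}\bigl(\|u(t)\|_{C^1(B_2)}+\|\dot u(t)\|_{L^2(B_2)}\bigr)\leq\e.
\end{equation}}
\end{lemma}

\begin{proof}
Otherwise, Lemma \ref{lemcompact} and \eqref{strong} produce a weak solution with $\mu=0$, $w_0=0$ and $u\neq0$. For this solution $u=w$ is bounded in $L^2$, and $\frac d{dt}\int\rho|u|^2=-2\|\nabla u\|_2^2$ for $t>0$. Hence $\int_0^1\|\nabla u\|_2^2\,dt<\infty$, and $\liminf_{t\to0}t\|\nabla u(t)\|_2^2=0$. Lemma \ref{lemsplit} with $k^2t=\delta$ gives $\liminf_{t\to0}\|u(t)\|_2\leq C_0\delta^{1/4}$ for every $\delta\in]0,1]$. Since the energy does not increase, $u=0$, a contradiction.
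\end{proof}

\section{Proof of Theorem \ref{thmmain}}

In the first subsection we prove \eqref{short} and \eqref{long} for regular solutions, and we estimate their particle flow. In the second we compare an arbitrary weak solution with a regular one. This gives uniqueness, and it also shows that all weak solutions are regular.

Throughout, $\e\in]0,\frac12[$ is a parameter and $\eta$ is given by Lemma \ref{lemsmall}. The constants $C_0$ do not depend on $\e$. We number the atoms so that $|\al_i|>\eta$ exactly for $1\leq i\leq n$, where $n\geq0$. The measure $\mu'=\mu-\sum_{i\leq n}\al_i\delta_{x_i}$ has no atom larger than $\eta$. So for $r$ small we have $|\mu'|(B(x,r))+\|w_0\|_{L^2(B(x,r))}\leq2\eta$ for all $x$. Consequently, for a regular solution and for $\la$ small enough,
\begin{equation}\label{far}
u_{\la,x}\mbox{ satisfies \eqref{small} whenever }|x-x_i|\geq\la/\eta\mbox{ for all }i\leq n.
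\end{equation}

\subsection{Short and long time asymptotics}

\begin{proof}[Proof of \eqref{short} and \eqref{long} for regular solutions]
Let $d(t)$ be the difference appearing in \eqref{short}. We shall use the bound
$$t^{\frac12}|\Theta_{\al,c}(t,x)|+t|\nabla\Theta_{\al,c}(t,x)|\leq C|\al|\bigl(1+|x|/\sqrt t\bigr)^{-1}.$$
On each ball $B(x_i,\sqrt t/\eta)$ with $i\leq n$, the quantity $t^{1/2}|d|+t|\nabla d|$ tends to $0$ uniformly as $t\to0$. This follows from Proposition \ref{propblowup}, and from dominated convergence for the sum over the other atoms. Outside these balls, \eqref{far} bounds the same quantity, for small $t$, by
$$C\Bigl(\e+M\eta+\sum_{|\al_i|\leq\eta}|\al_i|\Bigr).$$
This tends to $0$ with $\e$, so \eqref{short} holds for $q=\infty$. By \eqref{bounda} and \eqref{apriori}, $t^{\frac12}\|\nabla d\|_2$ is bounded, and so is $t^{\frac12-\frac1r}\|d\|_r$ for each $r\in]2,\infty[$. The other values of $q$ follow by interpolation.

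For \eqref{long}, we use Proposition \ref{propblowup} on $B(0,2\sqrt t/\eta)$. If $x$ lies outside this ball, then $B(x,\sqrt t/\eta)$ does not meet $B(0,\sqrt t/\eta)$. So Lemma \ref{lemsmall} applies to $u_{\sqrt t,x}$ for large $t$, and we conclude in the same way.
\end{proof}

From now on we assume that $x_1,\dots,x_n$ are Lebesgue points of $\rho_0$, and that
$$\e\leq\kappa\eqdefa(2\Gamma)^{-4},\qquad\mbox{where}\quad\Gamma\eqdefa1+\frac{M\rho^*}{4\pi}.$$
Let $(\rho,u)$ be a regular solution. Its flow $X_{t,s}$, from time $s>0$ to time $t>0$, is a measure preserving $C^1$ diffeomorphism. By \eqref{regbounds} alone, $\|\nabla X_{t,s}\|_\infty\leq(t/s)^{C_0}$ for $s<t$. This exponent is too large for our purpose, and we improve it.

\begin{lemma}\label{lemflow}
{\sl There is $T_0>0$ such that $\|\nabla X_{t,s}\|_\infty\leq C_0(t/s)^{\frac14}$ for $0<s<t\leq T_0$.}
\end{lemma}

\begin{proof}
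The vortex $\Theta_{\al,c}$ rotates the circle of radius $r$ with angular velocity
$$\Omega(t,r)=\frac{\al c}{8\pi t}\,\varphi\Bigl(\frac{cr^2}{4t}\Bigr),\qquad\varphi(y)=\frac{1-e^{-y}}y.$$
Since $\varphi$ decreases from $1$ to $0$, the total shear is
$$\int_0^\infty|r\pa_r\Omega(t,r)|\,dt=\frac{|\al|c}{4\pi}\int_0^\infty|\varphi'(y)|\,dy=\frac{|\al|c}{4\pi}.$$
So the flow of $\Theta_{\al_i,c_i}$ between any two times is $\Gamma$-Lipschitz.

We claim that $\|\nabla X_{t,\kappa t}\|_\infty\leq2\Gamma$ for small $t$, where matrices carry the operator norm. On $B(x_i,\sqrt t/\eta)$, $i\leq n$, this follows from Proposition \ref{propblowup}, because convergence of the velocities in $C([\kappa,1],C^1_{\rm loc})$ implies convergence of the flows in $C^1_{\rm loc}$. At any other point $x$, \eqref{far} applies with $\la=\sqrt t$. The rescaled trajectory then stays in $B_2$, and $|\nabla X_{t,\kappa t}(x)|\leq e^\e\leq2$.

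As $2\Gamma=\kappa^{-1/4}$, iteration gives $\|\nabla X_{t,\kappa^jt}\|_\infty\leq\kappa^{-j/4}$. If $\kappa^{j+1}t<s\leq\kappa^jt$, the interval $[s,\kappa^jt]$ contributes a factor $C_0$ by \eqref{regbounds}.
\end{proof}

\subsection{Uniqueness}

Let $(\tr,\tu)$ be any weak solution with the same data as the regular solution $(\rho,u)$. The dot still refers to $u$. The differences $\sigma=\tr-\rho$ and $z=\tu-u$ satisfy, for $t>0$,
\begin{equation}\label{eqdiff}
\left\{
\begin{aligned}
&\pa_t\sigma+\dive(\sigma u)=-\dive(\tr z),\\
&\pa_t(\tr z)+\dive(\tr\,\tu\otimes z)-\Delta z+\nabla\pi=-\sigma\dot u-\tr z\cdot\nabla u.
\end{aligned}
\right.
\end{equation}
We have $\PP(\tr z)(t)\rightharpoonup0$ in $L^2$ as $t\to0$. Indeed, $\tr z=\tr(\tu-a)-\rho w-\sigma w$. The projections of the first two products tend weakly to $\PP(\rho_0w_0)$, and $\sigma(t)\to0$ in $L^2_{\rm loc}$. We measure $z$ by the scale invariant quantity
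$$D(T)\eqdefa\sup_{0<t\leq T}\bigl(\|z(t)\|_2+\|\nabla z\|_{L^2(I_t\times\R^2)}\bigr),$$
which is finite by \eqref{apriori}. Ladyzhenskaya's inequality gives $\|z\|_{L^4(I_t\times\R^2)}\leq CD(t)$. Summing over dyadic intervals, we get
\begin{equation}\label{zL4}
\int_0^t(t/s)^{\frac14}\|z(s)\|_4\,ds\leq Ct^{\frac34}D(t).
\end{equation}

As in \cite{Da25,HSWZ}, we estimate $\sigma$ with the loss of one derivative. Since $z$ is divergence free, any constant can be subtracted from $\tr$ in the first equation of \eqref{eqdiff}. We use a different constant for each vortex. Put $c_0=0$, and for $0\leq i\leq n$ let
$$h_i(t)\eqdefa-\int_0^t\Bigl(\bigl(\tr(s)-c_i\bigr)\,(z(s)\cdot\nabla)X_{t,s}\Bigr)\circ X_{s,t}\,ds.$$

\begin{lemma}\label{lemdensity}
{\sl For $0<t\leq T_0$ and $0\leq i\leq n$, we have $\sigma(t)=\dive h_i(t)$ and
\begin{equation}\label{boundh}
\|h_i(t)\|_2\leq C_0tD(t),\qquad\|h_i(t)\|_4\leq C_0t^{\frac34}D(t).
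\end{equation}}
\end{lemma}

\begin{proof}
The bounds follow from Lemma \ref{lemflow} and \eqref{zL4}. Given $\psi\in C_c^\infty(\R^2)$, the function $\psi_s=\psi\circ X_{t,s}$ satisfies $\pa_s\psi_s+u\cdot\nabla\psi_s=0$. Hence, for $0<\tau<t$,
$$\int\sigma(t)\psi\,dx=\int\sigma(\tau)\psi_\tau\,dx+\int_\tau^t\!\!\int(\tr-c_i)z\cdot\nabla\psi_s\,dxds.$$
As $\tau\to0$, the last term tends to $-\int h_i(t)\cdot\nabla\psi\,dx$. Moreover $\sigma(\tau)$ is the divergence of $\int_0^\tau(\rho u-\tr\,\tu)\,ds$, whose $L^4$ norm is $O(\tau^{3/4})$ by \eqref{apriori}. Since $\|\nabla\psi_\tau\|_{4/3}=O(\tau^{-1/4})$ by Lemma \ref{lemflow}, the first term tends to $0$.
\end{proof}

For each $i$, the second equation of \eqref{eqdiff} can now be written as
\begin{equation}\label{eqz}
\pa_t(\tr z)-\Delta z+\nabla\pi=f_i-\dive F_i,
\end{equation}
with $f_i=h_i\cdot\nabla\dot u-\tr z\cdot\nabla u$ and $F_i=\tr\,\tu\otimes z+h_i\otimes\dot u$. By \eqref{apriori}, \eqref{regbounds} and \eqref{boundh},
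\begin{equation}\label{boundfF}
\|f_i(t)\|_1\leq C_0t^{-\frac12}D(t),\qquad\|F_i(t)\|_{4/3}\leq C_0t^{-\frac14}D(t).
\end{equation}
Applying $\PP_k$ to \eqref{eqz} and integrating from $0$, as in Lemma \ref{lemsplit}, we obtain
\begin{equation}\label{lowz}
\|\PP_k(\tr z)(t)\|_2\leq C_0k\sqrt t\,D(t)\qquad\mbox{if }k^2t\leq1\mbox{ and }t\leq T_0.
\end{equation}

We assume for the moment that $D(T)>0$ for all $T>0$, and we seek a contradiction. The next lemma says that the normalized difference cannot concentrate at a vortex.

\begin{lemma}\label{lemnear}
{\sl For $1\leq i\leq n$, the fields
$$z_\la(t,y)\eqdefa\frac{\la\,z(\la^2t,x_i+\la y)}{D(\la^2)},\qquad h_\la(t,y)\eqdefa\frac{h_i(\la^2t,x_i+\la y)}{\la\,D(\la^2)}$$
tend to $0$ in $L^8(I,L^2_{\rm loc})$ as $\la\to0$.}
\end{lemma}

\begin{proof}
Let $\tr_\la,\tu_\la,u_\la$ be the rescalings \eqref{scaling} at $x_i$. For $\la^2\leq T_0$, the relations \eqref{zL4}--\eqref{boundfF} hold for the rescaled fields on $]0,1]$, with $D$ replaced by $1$. By \eqref{speed}, $\tr_\la(t)\to c_i$ in $L^4_{\rm loc}$, uniformly for $t\leq1$. The trajectories of $u_\la$ move by at most $C_0$ during this time. So for each $r>0$, Lemma \ref{lemflow} and \eqref{zL4} give
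$$\sup_{t\leq1}\|h_\la(t)\|_{L^2(B_r)}\leq C_0\sup_{t\leq1}\|\tr_\la(t)-c_i\|_{L^4(B_{r+C_0})}\longrightarrow0.$$

Let $\phi\in C_c^\infty(\R^2)$ be divergence free. The function $t\mapsto\int\tr_\la z_\la\cdot\phi\,dx$ vanishes at $t=0$, and its derivative is bounded by $C_\phi t^{-1/2}$ in view of \eqref{eqz} and \eqref{boundfF}. It differs from $c_i\int z_\la\cdot\phi\,dx$ by a quantity that tends to $0$ uniformly in $t$. Such fields $\phi$ are dense in $\cH$. By Ascoli's theorem, any sequence $\la\to0$ thus has a subsequence along which $z_\la(t)\rightharpoonup\bar z(t)$ in $L^2$ for all $t\in]0,1]$. The limit lies in $L^\infty(]0,1[,\cH)\cap L^2_{\rm loc}(]0,1],H^1)$, and $\bar z(t)\rightharpoonup0$ as $t\to0$.

We pass to the limit in \eqref{eqz} for $t>0$. The terms containing $h_\la$ disappear by \eqref{regbounds}. By Proposition \ref{propblowup}, $\tu_\la\to\Theta_{\al_i,c_i}$ in $C(J,L^2_{\rm loc})$, and $u_\la$ has the same limit in $C(J,C^1_{\rm loc})$. Hence $\bar z$ solves \eqref{eqLiouville} with $\beta=0$, and $\bar z=0$ by Proposition \ref{propLiouville}.

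It follows that $\PP_kz_\la\to0$ pointwise and boundedly for each $k$. On the other hand, $\|z_\la-\PP_kz_\la\|_{L^2(I\times\R^2)}\leq k^{-1}$. So $z_\la\to0$ in $L^2(I,L^2_{\rm loc})$, and we conclude by using $\|z_\la(t)\|_2\leq1$.
\end{proof}

By \eqref{product}, applied to $(\tr,\tu)$, the energy $E(t)\eqdefa\int\tr|z|^2\,dx$ satisfies
\begin{equation}\label{energy}
E'(t)+2\|\nabla z(t)\|_2^2=2N(t),\qquad N\eqdefa-\int\bigl(\sigma\dot u+\tr z\cdot\nabla u\bigr)\cdot z\,dx.
\end{equation}

\begin{proposition}\label{propN}
{\sl For all sufficiently small $t$, there holds $\int_{I_t}|N(s)|\,ds\leq C_0\e^{\frac14}D(t)^2$.}
\end{proposition}

\begin{proof}
Rescale by $\la=\sqrt t$ and divide $z,\sigma,h_i$ by $D(t)$, keeping the same letters. We must show that $\int_I|N|\,ds\leq C_0\e^{1/4}$. The large atoms are now located at $y_i=x_i/\la$. For $1\leq i\leq n$, choose cutoffs $0\leq\chi_i\leq1$, equal to $1$ on $B(y_i,1/\eta)$, supported in $B(y_i,2/\eta)$, and with $|\nabla\chi_i|\leq C$. Their supports are disjoint for small $\la$. Let $\chi_0=1-\sum_{i=1}^n\chi_i$. By Lemma \ref{lemdensity}, $N=\sum_{i=0}^nN_i$, where
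$$N_i=\int h_i\cdot\nabla(\chi_i\,\dot u\cdot z)\,dx-\int\chi_i\,\tr\,(z\cdot\nabla u)\cdot z\,dx.$$

Tile the plane by unit squares $Q$. Let $A_i$ be the support of $\chi_i$, and let $e_i\leq C_0$ be the supremum of $\|\nabla u(s)\|_{L^\infty(Q)}+\|\dot u(s)\|_{L^2(Q)}$ over $s\in I$ and over the squares meeting $A_i$. On each square, the Sobolev and Gagliardo-Nirenberg inequalities give
$$\|\dot u\cdot z\|_{H^1(Q)}\leq C\|\dot u\|_{W^{1,4}(Q)}\|z\|_{H^1(Q)}\leq C\|\dot u\|_{L^2(Q)}^{\frac14}\|\dot u\|_{H^2(Q)}^{\frac34}\|z\|_{H^1(Q)}.$$
Summing over the squares with the Cauchy-Schwarz inequality, we get
$$|N_i|\leq C_0e_i^{\frac14}\bigl(1+\|\dot u\|_{H^2}\bigr)^{\frac34}\|z\|_{H^1}\|(z,h_i)\|_{L^2(A_i)}.$$
We integrate in time using \eqref{regular} and H\"older's inequality with $\frac38+\frac12+\frac18=1$:
$$\int_I|N_i|\,ds\leq C_0e_i^{\frac14}\|(z,h_i)\|_{L^8(I,L^2(A_i))}.$$
There are two types of terms.

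\noindent\textbf{Type 1:} $1\leq i\leq n$. The set $A_i$ lies in a ball of fixed radius around $y_i$. By Lemma \ref{lemnear}, the last factor tends to $0$ as $\la\to0$.

\noindent\textbf{Type 2:} $i=0$. The last factor is at most $C_0$ by \eqref{boundh}. A square meeting $A_0$ is contained in $B(y,2)$ for some $y\in A_0$, so $e_0\leq\e$ by \eqref{far}.

Adding the $n+1$ terms proves the proposition.
\end{proof}

\begin{proof}[Proof of the uniqueness statement in Theorem \ref{thmmain}]
Let $T\leq T_0$ be so small that Proposition \ref{propN} holds for $t\leq T$. Write $D=D(T)$ and $\delta=\e^{1/8}$. By \eqref{split} and \eqref{lowz} with $k^2t=\delta$, there is $C_1\geq2$, depending only on $(M,\rho_*,\rho^*)$, such that
$$E(t)\leq C_1\bigl(\delta D^2+\delta^{-1}t\|\nabla z(t)\|_2^2\bigr),\qquad0<t\leq T.$$
With $\gamma=2\delta/C_1$, the identity \eqref{energy} then gives
$$\frac d{dt}\bigl(t^\gamma E(t)\bigr)\leq\gamma t^{\gamma-1}C_1\delta D^2+2t^\gamma|N(t)|.$$
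Since $E$ is bounded, $t^\gamma E(t)\to0$ as $t\to0$. We integrate from $0$ and apply Proposition \ref{propN} on each interval $I_{2^{-j}t}$:
$$E(t)\leq\Bigl(C_1\delta+C_0\e^{\frac14}\sum_{j\geq0}2^{-j\gamma}\Bigr)D^2\leq C_0\e^{\frac18}D^2.$$
Integrating \eqref{energy} over $I_t$ gives the same bound for $\int_{I_t}\|\nabla z\|_2^2\,ds$. Taking the supremum over $t\leq T$, we arrive at
$$D^2\leq C_0\e^{\frac18}D^2.$$
We now fix $\e\leq\kappa$ so that $C_0\e^{1/8}<1$. This determines the constant $\eta$ of the theorem, and it contradicts $D>0$. Therefore $z=0$ on some interval $]0,T]$, and $\sigma=0$ there by Lemma \ref{lemdensity}.

For $t_0>0$, the time translate by $t_0$ of a weak solution is a weak solution with data
\begin{equation}\label{restart}
\bigl(\rho(t_0),\,K*e^{t_0\Delta}\mu+w(t_0)\bigr).
\end{equation}
These data satisfy \eqref{data} with $M$ replaced by $M'=M+C_0$, and the measure $e^{t_0\Delta}\mu$ has no atoms. So the local uniqueness just proved applies at every $t_0>0$. Since the set of times at which two solutions agree is closed, they agree for all times.
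\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thmmain}]
Existence is given by Proposition \ref{propexist}. Let $(\rho,u)$ be any weak solution, with no assumption on the atoms. By uniqueness for the data \eqref{restart}, each of its time translates is regular, with the constant corresponding to $M'$. Letting $t_0\to0$ shows that $(\rho,u)$ is itself regular with this constant. Hence \eqref{thmbound} follows from \eqref{apriori} and \eqref{regbounds}. The proof of \eqref{short} and \eqref{long} given in Subsection 3.1 applies to $(\rho,u)$, with $M'$ in place of $M$.
\end{proof}

\end{document}
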